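\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Rc}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\allowdisplaybreaks[3]

\begin{document}

\begin{abstract}
We prove that the expanding, spatially flat Friedmann solutions of the Einstein--Klein--Gordon system on the three-torus are nonlinearly unstable. For every $L$ there are smooth perturbations of arbitrarily small size $\varepsilon$ whose energy density grows to more than $L$ times its spatial mean. This happens before the universe has expanded by a factor $\Oc(\varepsilon^{-1})$, the scale predicted by linear theory. The mass of the field is fixed, and no Newtonian or fluid approximation is made. The proof rests on a low regularity treatment of the rest mass oscillations, which yields a monotonicity formula.
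\end{abstract}

\title[]{Nonlinear Jeans instability of flat Friedmann spacetimes for the Einstein--Klein--Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
We consider the Einstein--Klein--Gordon system
\begin{equation}\label{ekg}
\mathrm{Ric}(g)=d\phi\otimes d\phi+V(\phi)\,g,\qquad \Box_g\phi=V'(\phi),\qquad V(\phi)=\tfrac12\phi^2+\Oc(\phi^4),
\end{equation}
for a real scalar field $\phi$ on spacetimes with spatial sections $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. The potential $V$ is smooth, and the speed of light, the constant $8\pi G$ and the mass of the field are set to one. Examples are $\frac12\phi^2$, the potentials $\frac12\phi^2\pm\frac14\phi^4$ of the cubic Klein--Gordon equation, and the axion potential $1-\cos\phi$. The flat Friedmann solutions of \eqref{ekg} are given by
\begin{equation}\label{flrw}
\bar g=-dt^2+a(t)^2(dx^2+dy_1^2+dy_2^2),\qquad
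\ddot{\bar\phi}+3\bar H\dot{\bar\phi}+V'(\bar\phi)=0,\qquad 3\bar H^2=\tfrac12\dot{\bar\phi}^2+V(\bar\phi),
\end{equation}
with $\bar H=\dot a/a$. We call such a solution \emph{oscillating} if it exists on some interval $[t_*,\infty)$, satisfies $\bar H>0$, and $(\bar\phi,\dot{\bar\phi})\to0$ as $t\to\infty$. For $V=\frac12\phi^2$ every expanding solution is of this kind. At late times $a\sim t^{2/3}$, and the field behaves on average like dust \cite{Ren}. These spacetimes model the end of inflation and universes filled with scalar dark matter \cite{HOTW}.

Their gravitational (Jeans) instability has been predicted since the work of Khlopov, Malomed and Zeldovich \cite{KMZ}. In linear perturbation theory the density contrast grows like $a(t)$ by parametric resonance, see \cite{EFG,JLM}. The nonlinear stage is usually simulated with the Schr\"odinger--Poisson system \cite{MHE}, which is obtained from \eqref{ekg} by formal expansions \cite{GG,Sal}.

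The rigorous results closest to this question treat homogeneous solutions \cite{AHU,Ren}, or prove future \emph{stability} of other backgrounds. The latter include models with accelerated expansion \cite{Rin08,Rin09}, models with exponential potential and $a=t^p$, $p>2/3$ \cite{Ber}, and the Milne model \cite{FW,Wan}. Nonlinear growth of inhomogeneities is known for dust from explicit solutions \cite{Sze}, and for reduced Newtonian models \cite{Liu}. To our knowledge it has remained open whether the solutions \eqref{flrw} are nonlinearly unstable under the full system \eqref{ekg}.

The difficulty is that a perturbation of size $\varepsilon$ has to be followed through about $\varepsilon^{-3/2}$ oscillations of the field. Its growth is slow and shows only after averaging. Linear theory also indicates that the phase of $\phi$ varies by many periods across the torus long before the density contrast is of order one. The usual passage from linear to nonlinear instability \cite{Gre,GS} therefore does not apply directly, and when the contrast is large we have no bounds on higher derivatives.

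We overcome this by averaging over the rest mass oscillations, which Cabrera Calvo and Schratz \cite{CS} resolved to construct low regularity integrators for the Klein--Gordon equation with a large speed of light $c$. They integrate each harmonic of the rest mass phase $e^{ic^2t}$ separately and leave the dispersive evolution unexpanded. The remainder is then a commutator that costs one derivative on each factor, uniformly in $c$. In our problem the inverse Hubble rate takes the place of $c^2$. We use none of their estimates, but Lemma~\ref{lem:comm} resembles their device: it averages over the oscillations at all spatial frequencies at once, with errors that are controlled by a single energy. We show that for every $L$ there are perturbations of size $\varepsilon\to0$ such that
\begin{itemize}
\item[(I)] the energy density reaches $L$ times the critical density $3H^2$, and the Weyl curvature becomes comparably large,
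\item[(II)] the expansion rate $H$ and the mean density meanwhile remain comparable to those of the background, and
\item[(III)] this occurs at a scale factor $a\le C\varepsilon^{-1}$.
\end{itemize}

Our correctors are normal form corrections in the sense of Shatah \cite{Sha}, and one of them is a multiplier of Morawetz type \cite{Mor}. They lead to a relativistic analogue of the cosmic energy equation of Irvine and Layzer \cite{Irv,Lay}, from which we build an instability function in the manner of Chetaev \cite{Che}.\\

\noindent{\bf Outline of the paper.} Section~\ref{sec:system} reduces \eqref{ekg} in plane symmetry to a first order system. Section~\ref{sec:inst} derives the averaged equations and proves (I) and (II) in Theorem~\ref{thm:main}. Section~\ref{sec:time} proves (III) in Theorem~\ref{thm:time}.\\

\noindent{\bf Notation.} We write $A=\Oc(B)$ or $A\lesssim B$ if $|A|\le CB$ with $C$ depending only on $L$ and $V$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Constants that may depend on all parameters except $\varepsilon$ are indicated by $\Oc_*$. On functions of the time variable $\tau$ alone, a prime denotes $d/d\tau$.

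\section{Formulation as a first order system in areal time}\label{sec:system}
We use plane symmetric perturbations in areal coordinates (cf.\ \cite{TNR}),
\begin{equation}\label{metric}
g=-H^{-2}d\tau^2+e^{2\lambda}dx^2+e^{2\tau}(dy_1^2+dy_2^2),
\end{equation}
where $H>0$, $\lambda$ and $\phi$ depend on $(\tau,x)$. The background corresponds to $\lambda=\tau=\ln a$ and $H=\bar H$. The unit vector fields $D_0=H\partial_\tau$ and $D_1=e^{-\lambda}\partial_x$ satisfy
\begin{equation}\label{bracket}
[D_0,D_1]=-H^{-1}(D_1H)D_0-(D_0\lambda)D_1 .
\end{equation}
The energy density is $\rho=\frac12(D_0\phi)^2+\frac12(D_1\phi)^2+V(\phi)$, and \eqref{ekg} reads
\begin{equation}\label{ein}
\begin{gathered}
2HD_0\lambda+H^2=\rho,\qquad 2D_0H+3H^2=2V-\rho,\qquad 2D_1H=-D_0\phi\,D_1\phi,\\
D_0^2\phi+(D_0\lambda+2H)D_0\phi-HD_1(H^{-1}D_1\phi)+V'(\phi)=0 .
\end{gathered}
\end{equation}
The remaining Einstein equation follows from the Bianchi identity, since $H\neq0$.

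On a compact interval $I_V$ around $0$ we can write $V=\frac12U^2$ with a smooth diffeomorphism $U$ such that $\omega:=U'(\phi)=1+\Oc(\phi^2)$. We set
\[
q=\frac{U(\phi)}{\sqrt6H},\qquad p=\frac{D_0\phi}{\sqrt6H},\qquad w=\frac{D_1\phi}{\sqrt6H},
\]
\[
\Omega=\frac{\rho}{3H^2}=q^2+p^2+w^2,\qquad \delta=\Omega-1,\qquad \chi=p^2+w^2-q^2 .
\]
Thus $\delta$ is the density contrast, and $2q^2=1+\delta-\chi$. By \eqref{bracket}, the equations \eqref{ein} become
\begin{equation}\label{sys}
\begin{aligned}
D_0q&=\omega p+\tfrac32H(1+\chi)q,&\qquad D_0H&=-\tfrac32H^2(1+\chi),\\
D_0p&=D_1w-\omega q-3Hq^2p,& D_0\lambda&=H(1+\tfrac32\delta),\\
D_0w&=D_1p+H(2-3q^2)w,
\end{aligned}
\end{equation}
together with the constraints
\begin{equation}\label{con}
D_1q=(\omega+3Hqp)w,\qquad D_1H=-3H^2pw .
\end{equation}
In particular,
\begin{equation}\label{deltaeq}
D_0\delta=2D_1(pw)-3Hq^2\delta+4Hw^2 .
\end{equation}

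Written for $\phi$ instead of $q$, with $q^2=V/(3H^2)$ and $\omega q=V'/(\sqrt6H)$, the system \eqref{sys} is symmetric hyperbolic for all $\phi\in\mathbb R$ and $H>0$. The constraints propagate. Indeed, for $c_1=D_1\phi-\sqrt6Hw$ and $c_2=D_1H+3H^2pw$, formula \eqref{bracket} shows that $D_0c_1=-(D_0\lambda)c_1$ and that $D_0c_2$ is a linear combination of $c_1$ and $c_2$.

We use the following classical facts on quasilinear symmetric hyperbolic systems \cite[Chapter 2]{Maj}. Smooth periodic data have a unique local smooth solution. It extends as long as it stays in a compact subset of the state space and is bounded in $C^1$. If data are $\Oc_*(\varepsilon)$-close in every $C^k$ to those of a smooth solution on a compact time interval, then for small $\varepsilon$ their solution exists on that interval and stays $\Oc_*(\varepsilon)$-close in every $C^k$.

\begin{lemma}[Continuation]\label{lem:cont}
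A smooth solution of \eqref{sys}--\eqref{con} on a bounded interval $[\tau_0,\tau_1)$ with $\phi\in I_V$ and $\Omega\le L$ extends beyond $\tau_1$.
\end{lemma}
\begin{proof}
The derivatives $\partial_\tau\ln H$ and $\partial_\tau\lambda$ are bounded, hence so are $H$, $H^{-1}$ and $\lambda$. By \eqref{con}, $D_1q$ and $D_1H$ are bounded. Applying $D_1$ to the equations for $p$ and $w$ shows that $(D_0\mp D_1)D_1(p\pm w)$ is an affine function of $D_1p$ and $D_1w$ with bounded coefficients. Gronwall's lemma along the characteristics bounds $D_1p$ and $D_1w$. Finally, $\partial_\tau\partial_x\lambda=\frac32\partial_x\delta$ is bounded.
\end{proof}

\begin{lemma}[The background]\label{lem:bg}
For an oscillating Friedmann solution we have $\tau\to\infty$ as $t\to\infty$, and $\bar H^2e^{3\tau}$ has a limit $m_\infty\in(0,\infty)$. Moreover, $(q,p)=(0,1)$ at arbitrarily late times.
\end{lemma}
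\begin{proof}
Here $w=\delta=0$ and $D_0=d/dt$. For large $t$, \eqref{sys} gives
\[
\frac{d}{dt}\Big(\ln\bar H+\tfrac32\tau+\tfrac32\bar Hqp\Big)=\Oc(\bar H^2).
\]
If $\tau=\int\bar H\,dt$ stayed bounded, $\ln \bar H$ would converge, contrary to $\bar H\to0$. So $\tau\to\infty$. The $\tau$-derivative of the bracket is $\Oc(\bar H)$ and tends to zero. Hence $\bar H$ decays exponentially in $\tau$, and the bracket converges. The point $(q,p)$ moves on the unit circle with angular speed $1+\Oc(\bar H)$.
\end{proof}

\section{Instability at arbitrarily large density contrast}\label{sec:inst}
Fix $L\ge2$ and consider a smooth solution of period $1/j$ in $x$, where $j\in\mathbb N$. We denote the length of a period, the mean and the associated norm by
\[
\ell=\int_0^{1/j}e^\lambda dx,\qquad \av f=\frac1\ell\int_0^{1/j}f\,e^\lambda dx,\qquad \|f\|=\av{f^2}^{1/2},
\]
and put $h=\max_xH$. Then
\begin{equation}\label{mean}
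\av f'=\big\langle\partial_\tau f+\tfrac32(\delta-\av\delta)f\big\rangle,\qquad \av{D_1f}=0,\qquad \ell'=(1+\tfrac32\av\delta)\ell .
\end{equation}
We measure the inhomogeneity by
\[
p_1=D_1p,\qquad w_1=D_1w,\qquad n^2=w^2+p_1^2+w_1^2,\qquad K=\av{n^2},
\]
and collect the small quantities in
\[
\nu(\tau)=h\ell+(\ell K)^{1/2}+|\av\delta| .
\]
All lemmas and the corollary of this section concern a time interval on which
\begin{equation}\label{hyp}
\phi\in I_V,\qquad \Omega\le L,\qquad \ell\ge1,\qquad \nu\le\eta ,
\end{equation}
where $\eta=\eta(L,V)>0$ is sufficiently small. Note that $\delta$ is not assumed to be small, and that $p_1$ and $w_1$ are controlled only in $L^2$.

From $w^2\le K+\ell K$ and \eqref{con} we get
\begin{equation}\label{small}
|w|\lesssim\nu,\qquad h\le\nu,\qquad \max_x\ln H-\min_x\ln H\lesssim h\ell K^{1/2},\qquad H\asymp h .
\end{equation}
The letter $\ff$ stands for a smooth function of $(q,p,w,H)$ that may change from line to line. For instance, $\omega=1+H^2\ff$. Since $D_1(H\ff)=\Oc(Hn)$, Poincar\'e's inequality yields
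\begin{equation}\label{poinc}
\|H\ff-\av{H\ff}\|\lesssim h\ell K^{1/2}.
\end{equation}
By \eqref{sys} we also have
\begin{equation}\label{qp}
D_0(qp)=\chi+\Oc(n)+H\ff .
\end{equation}
By \eqref{bracket} and \eqref{con}, $D_0D_1=D_1D_0+3HpwD_0-H(1+\frac32\delta)D_1$. Applied to $p$ and $w$, this gives
\begin{equation}\label{diff}
\begin{aligned}
D_0w&=p_1+H(2-3q^2)w,\\
D_0p_1&=D_1w_1-w-H\big[12qpw+(3q^2+1+\tfrac32\delta)p_1\big]+\Oc(\nu Hn),\\
D_0w_1&=D_1p_1+H(1-3q^2-\tfrac32\delta)w_1+\Oc(\nu Hn).
\end{aligned}
\end{equation}

We now introduce a corrected contrast $d$ and its primitive $\xi$ by
\[
d=\delta\,(1-\tfrac32Hqp),\qquad D_1\xi=d-\av d,\qquad\av\xi=0,\qquad \zeta=H\xi .
\]
The gradient of $(q,p)$ splits, to leading order, into an angular and a radial part,
\[
v=pw-qp_1,\qquad b=qw+pp_1 ,\qquad\text{with}\quad D_1d=2b+\Oc(\nu n).
\]
Our argument follows the evolution of the moments
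\[
K,\qquad X=\av{v\zeta},\qquad G=\av{\zeta^2}.
\]
We also use
\[
E=K+G,\qquad B=\av{b^2},\qquad \Sigma=\av{w_1^2},\qquad Z=\av{(2\chi-\delta)w^2}.
\]
In Newtonian language, $K$ is a kinetic energy, $G$ a potential energy and $X$ a virial.

\begin{lemma}[Evolution of the contrast]\label{lem:zeta}
We have $|\zeta|\lesssim h\ell$, $\av{\delta\zeta^2}=\Oc(\nu G)$ and
\begin{align}
\av d'&=-\tfrac32(1+\av\delta)\av d+\Oc(h+K^{1/2}),\label{meand}\\
\partial_\tau\zeta&=2pw-(2+\tfrac32\chi)\zeta+\Oc(\nu|\zeta|+\nu K^{1/2}).\label{zetaeq}
\end{align}
In particular, $|\partial_\tau\zeta|\lesssim\nu$ and $\|\partial_\tau\zeta\|\lesssim E^{1/2}$.
\end{lemma}
\begin{proof}
The first bound follows from $|\xi|\lesssim\ell$. For the second, note that $\delta=d-\av d+\Oc(\nu)$ and
\[
\av{(d-\av d)\zeta^2}=-\tfrac13\av{\xi^3D_1H^2}=2\av{pw\zeta^3}.
\]
Next, \eqref{deltaeq} and $D_1H^{-1}=3pw$ give the exact identity
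\[
\partial_\tau(e^\lambda\delta)=\partial_x\Big(\frac{2pw}H\Big)+e^\lambda\Big[-\tfrac12\delta+\tfrac32\chi\delta+(4-6p^2)w^2\Big].
\]
By \eqref{qp} and \eqref{deltaeq} we have $\partial_\tau(e^\lambda Hqp\delta)=e^\lambda[\chi\delta+\Oc(n)+H\ff]$. Therefore
\begin{equation}\label{dlaw}
\partial_\tau(e^\lambda d)=\partial_x\Big(\frac{2pw}H\Big)+e^\lambda\Big[-\tfrac12d+\Oc(n)+H\ff\Big].
\end{equation}
Integration in $x$ yields \eqref{meand}.

We subtract $\partial_\tau(e^\lambda\av d)=e^\lambda[\av d'+\av d(1+\frac32\delta)]$ from \eqref{dlaw} and use $\delta=d+H\ff$. This gives
\[
D_1\Big[\partial_\tau\xi-\frac{2pw}H+\big(\tfrac12+\tfrac32\av d\big)\xi\Big]=R-\av R,\qquad R=\Oc(n)+H\ff+\av dH\ff ,
\]
where the constant $\av R$ is forced by periodicity. By \eqref{poinc}, $\|R-\av R\|\lesssim K^{1/2}$. So the bracket differs from its mean by $\Oc(\ell K^{1/2})$.

To find this mean, observe that $\av{pw/H}=\frac16\av{D_1H^{-2}}=0$. Moreover, $\av\xi=0$ and \eqref{mean} imply $\av{\partial_\tau\xi}=-\frac32\av{(\delta-\av\delta)\xi}$. Since $\av{(d-\av d)\xi}=\av{\xi D_1\xi}=0$, \eqref{poinc} bounds this by $\Oc(h\ell^2K^{1/2})$. Hence the bracket is $\Oc(\ell K^{1/2})$ pointwise. Multiplying by $H$ and using $\partial_\tau H=-\frac32(1+\chi)H$, we obtain \eqref{zetaeq}.
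\end{proof}

The next definition expresses that a term averages out.

\begin{defi}\label{def:equiv}
For functions $A_1,A_2$ of $\tau$ we write $A_1\equiv A_2$ if
\[
A_1-A_2=C'+\Oc(\nu E)\qquad\text{with a corrector}\qquad C=\Oc(\nu E).
\]
For functions $k_1,k_2$ of $(\tau,x)$, the relation $k_1\equiv k_2$ means $\av{k_1}\equiv\av{k_2}$.
\end{defi}

All correctors below are explicit means of the solution at time $\tau$. They come from the formula $\av{Hk}'=\av{D_0k}+\Oc(h\av{|k|})$, which shows that
\begin{equation}\label{rule}
D_0k\equiv0\quad\text{and}\quad(D_0\mp D_1)k\equiv0\qquad\text{whenever}\quad\av{|k|}\lesssim E ,
\end{equation}
with the exception of one multiplier in the proof of Lemma~\ref{lem:harm}. The rest mass oscillation is the rotation of $(q,p)$ generated by $\Rc=p\partial_q-q\partial_p$.

\begin{lemma}[Commutator identities]\label{lem:comm}
For every fixed polynomial $f(q,p)$ it holds that
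\begin{align}
(\Rc f)w^2+2fwp_1&\equiv0,\label{I1}\\
(\Rc f)wp_1+f(p_1^2-w^2-w_1^2)&\equiv0,\label{I2}\\
(\Rc f)n^2&\equiv0.\label{I3}
\end{align}
\end{lemma}
\begin{proof}
We have $D_0f=\Rc f+\Oc(n+H)$ and $D_1f=\Oc(n)$. By \eqref{small}, every cubic term that contains a factor $w$ is $\Oc(\nu n^2)$. Thus \eqref{I1} follows from \eqref{rule} and \eqref{diff} with $k=fw^2$. For \eqref{I2} we take $k=fwp_1$. The only term with an additional derivative is
\[
fwD_1w_1=D_1(fww_1)-fw_1^2-(D_1f)ww_1 ,
\]
and the commutator $(D_1f)ww_1$ is $\Oc(\nu n^2)$.

The choice $k=fn^2$ would produce cubic terms in $p_1$ and $w_1$ alone, which we cannot bound. We therefore adapt the coefficient to the characteristics. With $D_\pm=D_0\mp D_1$, $p_\pm=p\pm w$ and $a_\pm=p_1\pm w_1$, we have
\[
D_\pm q=p+\Oc(\nu),\qquad D_\pm p_\pm=-q+\Oc(\nu),\qquad D_\pm a_\pm=-w+\Oc(\nu n).
\]
Hence
\[
D_\pm\big(f(q,p_\pm)a_\pm^2\big)=(\Rc f)a_\pm^2-2fwa_\pm+\Oc(\nu n^2).
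\]
Adding the two signs gives $(\Rc f)(p_1^2+w_1^2)\equiv2fwp_1$. Together with \eqref{I1}, this is \eqref{I3}.
\end{proof}

\begin{lemma}[Averages of the harmonics]\label{lem:harm}
We have
\begin{gather}
p_1^2\equiv w^2+w_1^2,\qquad \delta p_1^2\equiv\delta w^2,\qquad \delta w_1^2\equiv0,\label{h0}\\
2qpwp_1\equiv-\chi w^2,\qquad \chi n^2\equiv0,\qquad \chi p_1^2\equiv-\chi w^2,\label{h2}\\
(pw+qp_1)\zeta\equiv0,\qquad (3q^2pw+q^3p_1)\zeta\equiv0,\qquad\chi\zeta^2\equiv0.\label{hz}
\end{gather}
Consequently,
\begin{equation}\label{KB}
K\equiv2\av{w^2}+2\Sigma,\qquad B\equiv\av{w^2}-Z+\tfrac12\Sigma .
\end{equation}
\end{lemma}
\begin{proof}
Up to $\Oc(\nu)$ we may replace $\delta$ by $q^2+p^2-1$ and $\chi$ by $p^2-q^2$. Note that
\[
\Rc(q^2+p^2)=0,\qquad\Rc(qp)=p^2-q^2,\qquad\Rc(p^2-q^2)=-4qp .
\]
From \eqref{I2} we obtain the first relation in \eqref{h0} and $\delta(p_1^2-w^2-w_1^2)\equiv0$. By \eqref{diff},
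\[
D_0(p_1w_1)=\tfrac12D_1(p_1^2+w_1^2-w^2)+\Oc(Hn^2).
\]
Since $|\zeta|+|\partial_\tau\zeta|\lesssim\nu$, it follows that
\[
\av{\zeta p_1w_1}'=\av{\xi D_0(p_1w_1)}+\Oc(\nu K)=-\tfrac12\av{\delta(p_1^2+w_1^2-w^2)}+\Oc(\nu K).
\]
As $\av{\zeta p_1w_1}=\Oc(\nu K)$, this shows $\delta(p_1^2+w_1^2-w^2)\equiv0$ and completes \eqref{h0}.

The first two relations in \eqref{h2} are \eqref{I1} and \eqref{I3} with $f=qp$. Identity \eqref{I2} with $f=p^2-q^2$ then gives $\chi(p_1^2+w^2-w_1^2)\equiv0$, and adding $\chi n^2\equiv0$ gives the third.

For \eqref{hz} we apply \eqref{rule} to $qw\zeta$, $q^3w\zeta$ and $qp\zeta^2$. Here we use $\|D_0\zeta\|\lesssim hE^{1/2}$ and $\av{n\zeta^2}\lesssim\nu E$.

Finally, we have $2q^2=1+\delta-\chi$ and $2p^2=1+\delta+\chi+\Oc(\nu)$. Thus
\[
b^2=q^2w^2+2qpwp_1+p^2p_1^2\equiv\tfrac12(1+\delta-\chi)w^2-\chi w^2+\tfrac12\big[(1+\delta-\chi)w^2+w_1^2\big],
\]
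which yields \eqref{KB}.
\end{proof}

We can now average the equations for the three moments.

\begin{lemma}[Evolution of $K$]\label{lem:K}
It holds that $K'\equiv-4\av{w^2}-6\Sigma+6Z$.
\end{lemma}
\begin{proof}
We use \eqref{mean} and \eqref{diff}. The top order terms contribute
\[
2\av{H^{-1}D_1(p_1w_1)}=-6\av{pwp_1w_1}=\Oc(\nu K).
\]
Up to $\Oc(\nu K)$, the derivative $K'$ is therefore the mean of
\[
4w^2-2p_1^2+2w_1^2-6q^2n^2-3\delta(p_1^2+w_1^2)+\tfrac32\delta n^2-24qpwp_1 .
\]
Since $6q^2=3+3\delta-3\chi$, this equals
\[
w^2-5p_1^2-w_1^2-\tfrac32\delta\big(w^2+3p_1^2+3w_1^2\big)+3\chi n^2-24qpwp_1 .
\]
By \eqref{h0} and \eqref{h2}, the last expression is $\equiv-4w^2-6w_1^2-6\delta w^2+12\chi w^2$.
\end{proof}

\begin{lemma}[Evolution of $X$]\label{lem:X}
It holds that $X'\equiv-\frac32X+2Z$.
\end{lemma}
\begin{proof}
From \eqref{sys}, \eqref{con}, \eqref{diff} and $\delta-\chi=2q^2-1$ we compute
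\begin{equation}\label{veq}
D_0v=D_1(w^2-qw_1)+H\big[2v+6q^2(pw+qp_1)\big]+\Oc(\nu Hn).
\end{equation}
By \eqref{mean},
\[
X'=\av{\xi D_0v}+\av{v\,\partial_\tau\zeta}+\tfrac32\av{\delta v\zeta}+\Oc(\nu E).
\]
Two integrations by parts give
\[
\av{\xi D_1(w^2-qw_1)}=\av{(d-\av d)(qw_1-w^2)}=-2\av{qwb+\delta w^2}+\Oc(\nu K).
\]
Inserting \eqref{zetaeq}, we find
\[
X'=\big\langle2w(pv-qb)-2\delta w^2\big\rangle+\big\langle\zeta\big[6q^2(pw+qp_1)+\tfrac32(\delta-\chi)v\big]\big\rangle+\Oc(\nu E).
\]
In the first mean, $2w(pv-qb)=2(p^2-q^2)w^2-4qpwp_1\equiv4\chi w^2$. In the second,
\begin{equation}\label{alg}
6q^2(pw+qp_1)+\tfrac32(\delta-\chi)v=-\tfrac32v+3(3q^2pw+q^3p_1),
\end{equation}
and \eqref{hz} applies.
\end{proof}

\begin{lemma}[Evolution of $G$]\label{lem:G}
It holds that $G'\equiv-4G+2X$.
\end{lemma}
\begin{proof}
By \eqref{mean} and Lemma~\ref{lem:zeta}, $G'=\av{4pw\zeta-(4+3\chi)\zeta^2}+\Oc(\nu E)$. Now write $2pw=v+(pw+qp_1)$ and use \eqref{hz}.
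\end{proof}

Combining Lemmas~\ref{lem:K}--\ref{lem:G} with \eqref{KB}, we arrive at relations with constant coefficients, although $\delta$ may be large.

\begin{cor}\label{cor:mom}
The moments satisfy
\[
K'\equiv K-6B-5\Sigma,\qquad X'\equiv-\tfrac32X+K-2B-\Sigma,\qquad G'\equiv-4G+2X .
\]
\end{cor}

\subsection{Monotonicity}
We set $\kappa=1/(4L)$ and
\[
P=3X-K-\tfrac34G,\qquad Y=X-\tfrac32G .
\]
The quantity $P$ is the binding energy that appears in the Layzer--Irvine equation.

\begin{lemma}\label{lem:mono}
There is a function $F=P+\kappa Y+\Oc(\nu E)$ such that $(e^\tau F)'\gtrsim e^\tau E$. If $F(\tau_0)>0$, then for $\tau\ge\tau_0$ we have $F>0$ and
\begin{equation}\label{growth}
(e^\tau F)'\ge\frac1{16L}\,e^\tau F,\qquad F\lesssim E\lesssim G\lesssim(h\ell)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $w^*=w-\frac32\zeta p$, $p^*=p_1+\frac32\zeta q$ and $J=\av{(w^*)^2+(p^*)^2+w_1^2}$. Then $J+G\asymp E$. Since $b=qw^*+pp^*$, we have $B\le LJ$. By Lemma~\ref{lem:zeta}, $\av{(q^2+p^2)\zeta^2}=G+\Oc(\nu G)$. Hence, up to errors $\Oc(\nu E)$,
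\[
J=K-3X+\tfrac94G,\qquad P=\tfrac32G-J,\qquad |Y|=|\av{\zeta(pw^*-qp^*)}|\le\tfrac12(J+G).
\]
Corollary~\ref{cor:mom} now gives
\[
P'+P\equiv J+2\Sigma,\qquad Y'+Y\equiv J-\tfrac12Y+\tfrac32G-2B-\Sigma .
\]
Let $C$ be the corrector of the first relation plus $\kappa$ times that of the second, and set $F=P+\kappa Y-C$. As $2\kappa B\le\frac12J$ and $\kappa\le\frac18$, we obtain for small $\eta$
\[
F'+F\ge\tfrac34\kappa(J+G)-\Oc(\nu E)\ge\tfrac12\kappa(J+G),\qquad F\le2G-\tfrac12J .
\]
So $e^\tau F$ is nondecreasing. When $F>0$ we get $J\le4G$ and $F'+F\ge\frac14\kappa F$. The bound on $G$ follows from $|\zeta|\lesssim h\ell$.
\end{proof}

\subsection{Stability of the expansion}
We use the index $0$ for values at time $\tau_0$ and write $s=\tau-\tau_0$.

\begin{lemma}\label{lem:exp}
Assume that $F(\tau_0)>0$ and $|\av d_0|\le h_0\ell_0$. Then for $s\ge0$
\begin{equation}\label{exp}
\ell=\ell_0e^{s}\big(1+\Oc(h_0\ell_0)\big),\qquad H=h_0e^{-3s/2}\big(1+\Oc(h_0\ell_0)\big),
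\end{equation}
and
\begin{equation}\label{integrable}
h\ell+|\av\delta|+\int_{\tau_0}^{\tau}\big(h\ell+|\av\delta|\big)\,d\tau\lesssim h_0\ell_0,\qquad \ell K\lesssim h_0^2\ell_0^3 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{growth} we have $K^{1/2}\lesssim h\ell$. Let $m=\av{\ln H+\frac32Hqp}+\frac32\tau$. From \eqref{sys}, \eqref{mean}, \eqref{small} and \eqref{qp} we obtain
\begin{equation}\label{meq}
m=\ln H+\tfrac32\tau+\Oc(h\ell),\qquad m'=\Oc(h\ell),\qquad(\ln\ell-\tau)'=\tfrac32\av\delta .
\end{equation}
Both derivatives are $\Oc(\eta)$, so that $h\ell\lesssim h_0\ell_0e^{-s/4}$. By \eqref{meand},
\[
|\av d|\lesssim e^{-s}h_0\ell_0+\int_0^se^{-(s-s')}h_0\ell_0e^{-s'/4}ds'\lesssim h_0\ell_0e^{-s/4}.
\]
As $\av\delta=\av d+\Oc(h)$, the first part of \eqref{integrable} follows. Integration of \eqref{meq} then gives \eqref{exp}. Finally, $\ell K\lesssim h^2\ell^3\lesssim h_0^2\ell_0^3$.
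\end{proof}

\subsection{Growth of the density contrast}
\begin{theorem}\label{thm:main}
Let $(\bar g,\bar\phi)$ be an oscillating Friedmann solution of \eqref{ekg}, let $\tau_*=\ln a(t_*)$, and fix $L\ge2$. Then for all sufficiently small $\varepsilon>0$ there are a time $\tau_\varepsilon<\infty$ and a smooth solution of \eqref{ekg} of the form \eqref{metric} on $[\tau_*,\tau_\varepsilon]\times\mathbb T^3$ with the following properties.
\begin{itemize}
\item[(a)] For every $k$, its Cauchy data at $\tau=\tau_*$ differ from those of $(\bar g,\bar\phi)$ by at most $C_k\varepsilon$ in $C^k(\mathbb T^3)$, with $C_k$ independent of $\varepsilon$.
\item[(b)] On the whole interval, $\frac12\le H/\bar H(\tau)\le2$, $\frac12\le\av\Omega\le2$ and $|w|\le\frac12$.
\item[(c)] At the final time, $\max_x\Omega(\tau_\varepsilon,x)=L$. In particular, $\max_x\rho\ge\frac{L}{32}\av\rho$ at that time.
\end{itemize}
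\end{theorem}
\begin{proof}
\emph{Choice of the parameters.} Having fixed $\eta=\eta(L,V)$, we choose $j$ with $m_\infty j^{-3}<\eta^4$. For the background, $\ell=e^\tau/j$. By Lemma~\ref{lem:bg}, $\bar H^2\ell^3\to m_\infty j^{-3}$, so that $\bar H\ell\to0$ and $\bar H\ell^2\to\infty$. We can thus pick a late time $\tau_0$ at which $(q,p)=(0,1)$ and $H_0=\bar H(\tau_0)$ satisfies
\begin{equation}\label{param}
H_0\ell_0<\eta^2,\qquad H_0^2\ell_0^3<\eta^4,\qquad H_0\ell_0^2>\eta^{-1}.
\end{equation}
We may also assume that $\bar He^{3s/2}/H_0\in[\frac34,\frac43]$ for $s\ge0$. Set $k_0=2\pi/\ell_0$ and $\beta=-k_0^2/(3H_0)$. By \eqref{param}, $\ell_0>\eta^{-3}$ and $|\beta|+k_0\lesssim\eta$.

\emph{The data.} At $\tau=\tau_0$ we prescribe $\lambda=\tau_0$ and
\begin{gather*}
\phi=-\frac{\sqrt6H_0\varepsilon}{k_0}\cos(2\pi jx),\qquad p=1+\frac{\beta\phi}{\sqrt6H_0},\\
H=H_0\exp\Big(-\frac{\sqrt6}2\phi-\frac{\beta\phi^2}{4H_0}\Big),\qquad w=\frac{D_1\phi}{\sqrt6H}.
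\end{gather*}
Then $D_1H=-\frac{\sqrt6}2HpD_1\phi=-3H^2pw$, so the constraints hold exactly. These data are $\Oc_*(\varepsilon)$-close to the background in every $C^k$. Solving backwards, we obtain (a), and (b) on $[\tau_*,\tau_0]$.

Up to errors $\Oc_*(\varepsilon^2)$ we have
\begin{gather*}
v=w=\varepsilon\sin(2\pi jx),\qquad p_1=\beta\varepsilon\sin(2\pi jx),\qquad w_1=k_0\varepsilon\cos(2\pi jx),\\
d=-2\beta k_0^{-1}\varepsilon\cos(2\pi jx),\qquad \zeta=\tfrac23\varepsilon\sin(2\pi jx).
\end{gather*}
For small $\varepsilon$, the inequalities \eqref{param} hold with $h_0$ in place of $H_0$, the conditions \eqref{hyp} hold strictly at $\tau_0$, and $|\av d_0|\le h_0\ell_0$. Moreover, up to errors $\Oc(\eta\varepsilon^2)$,
\begin{equation}\label{init}
K_0=\tfrac12\varepsilon^2,\qquad X_0=\tfrac13\varepsilon^2,\qquad G_0=\tfrac29\varepsilon^2,\qquad F(\tau_0)=\tfrac13\varepsilon^2 .
\end{equation}
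In particular, $F(\tau_0)>0$.

\emph{The exit time.} Let $[\tau_0,\tau_\varepsilon)$ be the maximal interval on which the solution exists and satisfies \eqref{hyp}. By Lemmas~\ref{lem:mono} and \ref{lem:exp},
\begin{equation}\label{squeeze}
F(\tau_0)\,e^{s/(16L)}\le e^sF\lesssim e^s(h\ell)^2\lesssim(h_0\ell_0)^2 .
\end{equation}
Hence $\tau_\varepsilon<\infty$. By Lemma~\ref{lem:cont} the solution extends beyond $\tau_\varepsilon$.

Lemma~\ref{lem:exp} and \eqref{param} give $\nu\lesssim\eta^2$ and $\ell\ge\ell_0/2$ on $[\tau_0,\tau_\varepsilon]$. Also $|U(\phi)|\le\sqrt{6L}\,\eta$. For small $\eta$, all conditions in \eqref{hyp} other than $\Omega\le L$ are therefore strict at $\tau_\varepsilon$. This proves that $\max_x\Omega(\tau_\varepsilon,x)=L$. Assertion (b) follows from \eqref{exp}, \eqref{small} and $\nu\lesssim\eta^2$, and it implies the bound on $\rho=3H^2\Omega$.
\end{proof}

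\begin{rem}\label{rem:weyl}
The growth is not an effect of the foliation. The plane tangent to the symmetry orbits has sectional curvature $H^2$. By \eqref{ekg}, the corresponding component of the Weyl tensor in an orthonormal frame is
\[
H^2-\tfrac13\big(V-\tfrac12g(\nabla\phi,\nabla\phi)\big)=-H^2(\delta-2w^2).
\]
It vanishes on every Friedmann spacetime. For the solutions of Theorem~\ref{thm:main} its modulus reaches at least $(L-\frac32)H^2$.
\end{rem}

\section{The time scale of the instability}\label{sec:time}
Estimate \eqref{squeeze} alone gives $e^{\tau_\varepsilon}=\Oc_*(\varepsilon^{-32L})$. We now improve the exponent to $1$. Throughout this section we consider the solutions constructed above, with $\eta$ decreased if necessary. We define $s_1$ by
\[
\varepsilon e^{s_1}=\eta\,h_0\ell_0 ,
\]
take $\varepsilon$ so small that $s_1\ge1$, and let $I$ be the interval $0\le s\le\min(s_1,\tau_\varepsilon-\tau_0)$.

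\begin{lemma}[Upper bound]\label{lem:up}
On $I$ we have $E\lesssim\varepsilon^2e^s$. Moreover, $\int_I\nu\,ds\lesssim\eta^2$.
\end{lemma}
\begin{proof}
Let $I'\subset I$ be an initial subinterval and put $M=\sup_{I'}e^{-s}E$. By \eqref{exp}, \eqref{integrable} and \eqref{param},
\[
\sup_{I'}\nu+\int_{I'}\nu\,ds\lesssim\eta^2+\ell_0^{1/2}M^{1/2}e^{s_1}\lesssim\eta^2+\eta^3M^{1/2}\varepsilon^{-1}=:\mu .
\]
We have $2X\le LK+G$. By Corollary~\ref{cor:mom} there are correctors $C_1,C_2=\Oc(\nu E)$ with
\[
(K-C_1)'\le K-C_1+\Oc(\nu E),\qquad(G-C_2)'\le-3(G-C_2)+LK+\Oc(\nu E).
\]
The first inequality and \eqref{init} give $e^{-s}K\lesssim\varepsilon^2+\mu M$. The second then gives the same bound for $e^{-s}G$. Thus
\[
M\lesssim\varepsilon^2+\eta^2M+\eta^3\varepsilon^{-1}M^{3/2}.
\]
Since $M$ depends continuously on $I'$ and is initially $\Oc(\varepsilon^2)$, we conclude that $M\lesssim\varepsilon^2$ and $\mu\lesssim\eta^2$.
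\end{proof}

\begin{lemma}[Lower bound]\label{lem:low}
On $I$ we have $K\gtrsim\varepsilon^2e^s$.
\end{lemma}
\begin{proof}
We show that one Fourier mode of $v$, suitably weighted, is almost conserved. Let $y(\tau,x)\in\mathbb R/\mathbb Z$ be the normalised arclength, determined by $D_1y=1/\ell$, $y(\tau_0,x)=jx$ and $\av{\partial_\tau y}=0$. Then $D_1\partial_\tau y=\frac32(\delta-\av\delta)/\ell$. By \eqref{poinc},
\[
\|\partial_\tau y\|\lesssim\|\xi\|/\ell+h\ell K^{1/2}\lesssim E^{1/2}/(h\ell).
\]
The function $\psi=H\ell\sin(2\pi y)$ therefore satisfies
\[
\partial_\tau\psi=\big(-\tfrac12-\tfrac32\chi+\tfrac32\av\delta\big)\psi+R_\psi,\qquad\|R_\psi\|\lesssim E^{1/2}.
\]
Let $\Pi=\av{v\psi}$. We compute $\Pi'$ from \eqref{mean} and \eqref{veq}. Integrating by parts twice, the flux term contributes
\[
\av{\ell\sin(2\pi y)D_1(w^2-qw_1)}=-2\pi\av{\cos(2\pi y)(w^2-qw_1)}=\Oc(K+K^{1/2}/\ell).
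\]
By \eqref{alg}, the terms that multiply $\psi$ add up to
\[
2v+6q^2(pw+qp_1)-\tfrac12v+\tfrac32(\delta-\chi)v=3(3q^2pw+q^3p_1).
\]
Furthermore,
\[
\av{Hq^3w\psi}'=\av{(3q^2pw+q^3p_1)\psi}+\Oc(\nu h\ell E^{1/2}+E).
\]
Altogether,
\begin{equation}\label{Pi}
\big(\Pi-3\av{Hq^3w\psi}\big)'=\Oc\Big(E+\Big(\nu+\frac1{h\ell^2}\Big)h\ell E^{1/2}\Big).
\end{equation}
On $I$, Lemma~\ref{lem:up}, \eqref{exp} and \eqref{param} give
\[
h\ell E^{1/2}\lesssim\varepsilon h_0\ell_0,\qquad\int_IE\,ds\lesssim\eta\varepsilon h_0\ell_0,\qquad\int_I\Big(\nu+\frac1{h\ell^2}\Big)ds\lesssim\eta .
\]
The corrector in \eqref{Pi} is $\Oc(\eta\varepsilon h_0\ell_0)$ as well. Since $\Pi(\tau_0)=\frac12\varepsilon h_0\ell_0+\Oc_*(\varepsilon^2)$, we obtain $\Pi\ge\frac14\varepsilon h_0\ell_0$ on $I$. The claim follows from $\Pi\lesssim h\ell K^{1/2}\lesssim h_0\ell_0e^{-s/2}K^{1/2}$.
\end{proof}

\begin{theorem}\label{thm:time}
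The solutions in Theorem~\ref{thm:main} can be chosen such that
\[
e^{\tau_\varepsilon}\le C\varepsilon^{-1},
\]
where $C$ depends on $L$ and on the background, but not on $\varepsilon$.
\end{theorem}
\begin{proof}
If $\tau_\varepsilon\le\tau_0+s_1$, there is nothing to prove. Otherwise Lemmas~\ref{lem:mono} and \ref{lem:low} give
\[
e^{s_1}F(\tau_0+s_1)\gtrsim\int_0^{s_1}\varepsilon^2e^{2s}ds\gtrsim(\eta h_0\ell_0)^2 .
\]
For $s_1\le s\le\tau_\varepsilon-\tau_0$ we then deduce from \eqref{growth} and \eqref{squeeze} that
\[
(\eta h_0\ell_0)^2e^{(s-s_1)/(16L)}\lesssim e^sF\lesssim(h_0\ell_0)^2 .
\]
Hence $\tau_\varepsilon-\tau_0-s_1$ is bounded in terms of $L$ and $V$.
\end{proof}

\begin{rem}
In terms of the time of the background, Theorem~\ref{thm:time} reads $t=\Oc_*(\varepsilon^{-3/2})$. Since $G\asymp E$, Lemmas~\ref{lem:up} and \ref{lem:low} also give
\[
\|\xi\|/\ell\asymp\frac{\varepsilon e^{s}}{h_0\ell_0}\qquad\text{on } I .
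\]
The left-hand side is the $\dot H^{-1}$ norm of the corrected contrast in the variable $y$. In this norm, the law $\delta\propto a$ of linear theory thus holds on $I$ for the nonlinear solution, from above and from below.
\end{rem}

\begin{rem}
The wave number $j$ of the perturbation depends on $L$, and every sufficiently large $j$ is admissible. We make no assertion about the solutions after the time $\tau_\varepsilon$. In particular, we do not show that a single perturbation has unbounded contrast as $\tau\to\infty$, or that black holes form.
\end{rem}

\end{document}
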